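\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Ballistic transport in the Toda and Ablowitz--Ladik lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Toda lattice and the defocusing Ablowitz--Ladik lattice are isospectral flows on Jacobi and CMV matrices. We attach the two ends of each lattice to Langevin reservoirs and leave the bulk Hamiltonian. We prove that there is a unique stationary state, and we bound the current which it carries above and below by positive constants independent of the length of the lattice. In particular, Fourier's law fails for the Toda lattice at all temperatures, pressures and coupling strengths.
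\end{abstract}

\maketitle

\section{Introduction}

The defocusing Ablowitz--Ladik (AL) lattice \cite{AL} is tied to the CMV matrices \cite{CMV} as closely as the Toda lattice is tied to the Jacobi matrices \cite{F}. Nenciu \cite{Ne} found its Lax pair, and the underlying Poisson geometry was worked out by Li \cite{L} and by Killip and Nenciu \cite{KN}: finite CMV matrices arise from dressing orbits in the unitary group, and the traces of their powers generate the AL hierarchy. A long-standing prediction about conservation laws of this kind is that they allow heat to cross a lattice without bulk resistance. Toda \cite{T} argued for this on the basis of solitons, and Zotos \cite{Z} on the basis of Mazur's inequality \cite{M}. For isolated lattices there is now a detailed hydrodynamic picture; see \cite{Sp} for the AL lattice and \cite{AN} for a recent theorem on the Toda lattice. A conduction experiment, however, involves an open system, whose Lax matrix is no longer isospectral.

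In the standard experiment, the ends of a chain of $N$ particles are attached to heat baths, and one asks how the stationary current $J_N$ depends on $N$. Fourier's law predicts the order $1/N$. For the harmonic chain, Rieder, Lebowitz and Lieb \cite{RLL} and Nakazawa \cite{Na} computed the Gaussian stationary state and found that $J_N$ does not decay. For anharmonic chains with a Hamiltonian bulk, finding the order of $J_N$ is a basic open problem \cite{BLR}, \cite{LLP}. A unique stationary state is known to exist for a class of potentials which behave like powers at infinity \cite{EPR1}, \cite{CEHR}, and the current is known to be positive \cite{EPR2}, but without control of its dependence on $N$. These results do not cover the Toda potential. The order of the current has been found for chains with noise in the bulk \cite{BO} and for boundary driven quantum spin chains \cite{P}. We know of no such result for a smooth anharmonic Hamiltonian chain.

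In this paper we answer the question for the Toda lattice and give the corresponding result for the AL lattice. Consider $N\ge2$ Toda particles under a pressure $P>0$, with the end particles coupled with strength $\gamma>0$ to Langevin baths at temperatures $T_1\neq T_N$. Our main result, Theorem \ref{main}, together with Proposition \ref{exist}, says that there is exactly one stationary state and that
\begin{equation}
0<c\le \frac{J_N}{T_1-T_N}\le\frac\gamma2 ,
\end{equation}
where $c$ does not depend on $N$. No parameter is assumed to be small. The bound is explicit near equilibrium, and it implies that local thermal equilibrium fails at every site. In Theorem \ref{mainAL} we obtain bounds of the same kind for the mass current and the energy current of the AL lattice.

The traces of powers of the Lax matrix change only through the ends of the chain, and we use this in three ways. The even traces, after a boundary correction, are Lyapunov functions which control the spectral measures of the two end sites uniformly in $N$. A virial identity for the cubic trace yields the existence of the stationary state. Finally, stationarity of the cubic trace compares the two ends directly, however far apart they are, with an error which is controlled by the entropy production. Section 2 contains the general facts which we need. The two lattices are treated in Sections 3 and 4.

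\section{Stationary states and entropy production}

Let $\Omega\subset\R^d$ be open, let $m$ be a measure on $\Omega$ with a smooth positive density, and let $A$ be a vector field which preserves $m$. Functions and vector fields are understood to be smooth. A \emph{reservoir} $b$ consists of a real function $\Phi_b$ and finitely many vector fields $\xi_{b,l}$. We put $\Gamma_b(F,G)=\sum_l(\xi_{b,l}F)(\xi_{b,l}G)$ and $\Gamma_b(F)=\Gamma_b(F,F)$, and define operators $\Delta_b$ and $S_b$ by
\begin{equation}\label{defS}
\int(\Delta_bF)G\,dm=-\int\Gamma_b(F,G)\,dm\quad(G\in C_c^\infty),\qquad S_b=\Delta_b-\Gamma_b(\Phi_b,\cdot).
\end{equation}
Thus $S_b$ is reversible for the Gibbs measure $e^{-\Phi_b}m$. Given one or two reservoirs, we consider the diffusion with generator $\G=A+\sum_bS_b$. With $\Gamma=\sum_b\Gamma_b$, we have
\begin{equation}\label{leib}
\G(FG)=F\G G+G\G F+2\Gamma(F,G).
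\end{equation}
We make two assumptions.
\begin{itemize}
\item[(H1)] There is a function $h\ge0$ with compact sublevel sets such that $\G h$ is bounded above.
\item[(H2)] The $\xi_{b,l}$ and their iterated brackets with $A$ and with one another span the tangent space at every point.
\end{itemize}
By (H1) the diffusion does not explode. We denote its semigroup by $\mathcal P_t$ and call an invariant probability measure a \emph{stationary state}. Note that $\G-A-\sum\xi_{b,l}^2$ is a combination of the $\xi_{b,l}$ with smooth coefficients. Hence, by (H2) and H\"ormander's theorem \cite{H}, the operators $\partial_t-\G$ and $\G^*$ (the adjoint relative to $m$) are hypoelliptic. It follows that $\mathcal P_t$, $t>0$, maps bounded Borel functions to continuous functions, and that every stationary state has a smooth density $f$ relative to $m$.

The next proposition collects known techniques in the form in which we shall use them. For the entropy balance in (e) see \cite{EPR2}, and for bounds on currents of the type \eqref{tur} see \cite{BO}, \cite{DS}. We include the proofs because we have little integrability at our disposal.

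\begin{proposition}\label{gen}
(a) If some function $U$ is bounded below and satisfies $\G U\le-1$ outside a compact set, then a stationary state exists.

\noindent(b) If $Ah=0$, and the only orbit of $A$ contained in $\{\Gamma(h)=0\}$ is a single fixed point, then there is at most one stationary state.

\noindent In the remaining parts, $\av{\cdot}$ denotes the mean in a stationary state $\mu=fm$.

\noindent(c) If $U$ is bounded below, $g\ge0$ and $\G U\le C-g$, then $\av g\le C$.

\noindent(d) If $\G F$ and $\Gamma(F)$ are integrable, then $\av{\G F}=0$.

\noindent(e) Suppose that $\G h$, $\Gamma(h)$, $\Gamma_b(\Phi_b)$ and $\Delta_b\Phi_b$ are integrable. Then the numbers $D_b=\av{\Gamma_b(\Phi_b+\log f)}\ge0$ satisfy
\begin{equation}\label{ep}
\sum_bD_b=\sigma,\qquad\text{where}\quad\sigma=-\sum_b\av{S_b\Phi_b}.
\end{equation}
Moreover, whenever $S_bF$ and $\Gamma_b(F)$ are integrable,
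\begin{equation}\label{tur}
\av{S_bF}^2\le D_b\,\av{\Gamma_b(F)}.
\end{equation}
\end{proposition}

\begin{proof}
(a) By It\^o's formula, the averages $t^{-1}\int_0^t\mathcal P_s(x,\cdot)\,ds$ give the compact set a mass bounded away from zero for large $t$. Hence they have a nonzero vague limit point $\mu$. For $0\le F\in C_c$ the function $\mathcal P_tF$ is continuous and nonnegative, so $\mu(\mathcal P_tF)\le\mu(F)$. Since $\mu$ is finite and $\mathcal P_t1=1$, it is invariant.

(b) Along the vector field $A-\sum(\xi_{b,l}h)\xi_{b,l}$ we have $\dot h=-\Gamma(h)$. By LaSalle's principle every trajectory of this field converges to the fixed point $x_*$. By the support theorem \cite{SV}, the support of a stationary state is forward invariant under this field, and so it contains $x_*$. If there were two stationary states, there would be two mutually singular ones $\mu,\mu'$. Choose a set $B$ with $\mu(B)=1$ and $\mu'(B)=0$. The continuous function $\mathcal P_11_B$ equals $1$ on the support of $\mu$ and $0$ on the support of $\mu'$, which is impossible.

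(c) By It\^o's formula and localization,
\[
\frac1t\int_0^t\mathcal P_s(g\wedge k)\,ds\le\min\Bigl(k,\;C+\frac{U-\inf U}{t}\Bigr).
\]
Integrate against $\mu$, and let first $t$ and then $k$ tend to infinity.

(d) For the stationary process $X_t$, the difference $F(X_1)-F(X_0)$ is the sum of $\int_0^1\G F(X_s)\,ds$ and the increment of a square integrable martingale. So it is integrable with mean $\av{\G F}$. If $F$ is truncated at $\pm k$, the corresponding difference has mean zero and is dominated by $|F(X_1)-F(X_0)|$. Let $k\to\infty$.

(e) Let $\chi_k=\chi(h/k)$, where $\chi$ is nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\G\chi_k$ and $\Gamma(\chi_k)$ tend to zero in $L^1(\mu)$. Put $w=\sum_b\Delta_b\Phi_b$. Since $\G^*f=0$, the chain rule gives
\[
\G^*\Psi(f)=\Psi''(f)\Gamma(f)-w\bigl(f\Psi'(f)-\Psi(f)\bigr).
\]
Take $\Psi(0)=\Psi'(0)=0$ and $\Psi''(s)=1/\bigl((s+\epsilon)(1+\epsilon s)\bigr)$. Then $0\le\Psi(s)\le C_\epsilon s$, and $s\Psi'(s)-\Psi(s)$ increases to $s$ as $\epsilon\downarrow0$. We integrate against $\chi_k\,dm$, let $k\to\infty$ and then let $\epsilon\downarrow0$. As $df=0$ wherever $f=0$, the result is
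\begin{equation}\label{fisher}
\av{\Gamma(\log f)}=\av w.
\end{equation}
In particular $D_b<\infty$. Now take $G=\chi_kf$ in \eqref{defS} and let $k\to\infty$. This gives
\[
\av{S_bF}=-\av{\Gamma_b(F,\Phi_b+\log f)},
\]
and \eqref{tur} follows from the Cauchy--Schwarz inequality. For $F=\Phi_b$ the same identity reads $\av{\Delta_b\Phi_b}=-\av{\Gamma_b(\Phi_b,\log f)}$. Expanding the square in $D_b$ and using \eqref{fisher}, we obtain $\sum_bD_b=\sum_b\av{\Gamma_b(\Phi_b)}-\av w=\sigma$.
\end{proof}

\section{Jacobi matrices and heat baths}

Let $N\ge2$. The phase space is $\R^{2N-1}$, with Lebesgue measure and with the momenta $p_1,\dots,p_N$ and the distances $r_n=q_{n+1}-q_n$, $1\le n<N$, as coordinates. We put $x_n=e^{-r_n}$ and $x_0=x_N=0$. Given $P,\gamma,T_1,T_N>0$ and independent Brownian motions $W_1,W_N$, the equations of motion are
\begin{equation}\label{toda}
\begin{aligned}
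dr_n&=(p_{n+1}-p_n)\,dt,\\
dp_n&=(x_{n-1}-x_n)\,dt+\delta_{n1}\bigl((P-\gamma p_1)\,dt+\sqrt{2\gamma T_1}\,dW_1\bigr)\\
&\qquad+\delta_{nN}\bigl((-P-\gamma p_N)\,dt+\sqrt{2\gamma T_N}\,dW_N\bigr).
\end{aligned}
\end{equation}
From now on $b$ ranges over $\{1,N\}$, and in this section $\partial_b=\partial/\partial p_b$. Let $A_0$ be the vector field of the free Toda lattice, obtained by setting $P=\gamma=0$. Then
\[
\G=A_0+B,\qquad B=P(\partial_1-\partial_N)+\sum_bS_b,\qquad S_b=\gamma(T_b\partial_b^2-p_b\partial_b).
\]

Let $L$ be the $N\times N$ Jacobi matrix with $L_{nn}=p_n$ and $L_{n,n+1}=L_{n+1,n}=\sqrt{x_n}$, and put
\[
K=\tfrac12\tr L^2=\tfrac12\sum p_n^2+\sum x_n,\qquad R=\sum r_n,\qquad H=K+PR+h_0 .
\]
The constant $h_0$ is chosen so large that
\begin{equation}\label{coer}
H\ge1+\tfrac12K+\tfrac P2\sum|r_n| .
\end{equation}
We are in the setting of Section 2 with $A=A_0+P(\partial_1-\partial_N)$, $\xi_b=\sqrt{\gamma T_b}\,\partial_b$, $\Phi_b=H/T_b$ and $h=H$. Indeed, $AH=0$ and
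\begin{equation}\label{GH}
\G H=\gamma\sum_b(T_b-p_b^2),\qquad\Gamma(H)=\gamma\sum_bT_bp_b^2,
\end{equation}
which gives (H1). Condition (H2) follows by induction from $[\partial_{p_n},A]=\partial_{r_{n-1}}-\partial_{r_n}$ (with $\partial_{r_0}=\partial_{r_N}=0$) and $[\partial_{r_n},A]=x_n(\partial_{p_n}-\partial_{p_{n+1}})$.

Flaschka's equation \cite{F} reads $A_0L=[\mathsf B,L]$, where $\mathsf B$ is the skew-symmetric tridiagonal matrix with $\mathsf B_{n+1,n}=\frac12\sqrt{x_n}$. It gives the local conservation laws
\begin{equation}\label{loc}
A_0(L^k)_{nn}=j^{(k)}_{n-1}-j^{(k)}_n,\qquad j^{(k)}_n=\sqrt{x_n}\,(L^k)_{n,n+1},\qquad j_0^{(k)}=j^{(k)}_N=0.
\end{equation}
We have $j_n^{(1)}=x_n$. For $k=3$ we drop the superscript, and find
\begin{equation}\label{cubic}
\begin{aligned}
(L^3)_{nn}&=p_n^3+x_{n-1}(p_{n-1}+2p_n)+x_n(2p_n+p_{n+1}),\\
j_n&=x_n(p_n^2+p_np_{n+1}+p_{n+1}^2+x_{n-1}+x_n+x_{n+1})\ge\tfrac34x_np_n^2+x_n^2 .
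\end{aligned}
\end{equation}
For $k\ge1$ and $1\le n<N$, we introduce
\begin{gather*}
\Lambda_k=\bigl((L^{2k})_{11}+(L^{2k})_{NN}\bigr)^{1/2k},\qquad \Lambda=\Lambda_2,\qquad Y_n=\sum_{i\le n}(L^3)_{ii},\\
U_k=\frac1{2k}\tr L^{2k}+\gamma(L^{2k-1})_{11}-\gamma(L^{2k-1})_{NN}.
\end{gather*}

\begin{proposition}\label{mom}
The following hold with constants $C$ which depend only on $k$, $\gamma$, $P$ and an upper bound for $T_1,T_N$. In particular, they do not depend on $N$.

\noindent(a) $U_k\ge\frac1{4k}\tr L^{2k}-C$ and $\G U_k\le C-\frac\gamma2\Lambda_k^{2k}$.

\noindent(b) $\sum_n|B(L^3)_{nn}|\le C(1+\Lambda)^3$. Consequently, $\G Y_n\le C(1+\Lambda)^3-j_n$.

\noindent(c) In every stationary state, $\av{\Lambda_k^{2k}}\le C$ and $\av{j_n}\le C$.
\end{proposition}

\begin{proof}
(a) By the spectral theorem and the inequalities of Cauchy--Schwarz and Jensen,
\begin{equation}\label{jen}
|(L^i)_{bb'}|\le\Lambda_k^i\qquad(0\le i\le2k,\ \ b,b'\in\{1,N\}).
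\end{equation}
Since $\Lambda_k^{2k}\le\tr L^{2k}$, this gives the lower bound for $U_k$. Next, we have
\[
p_b=L_{bb},\qquad\partial_b\tr L^i=i(L^{i-1})_{bb},\qquad\partial_b(L^i)_{nn'}=\sum_{l=0}^{i-1}(L^l)_{nb}(L^{i-1-l})_{bn'} .
\]
Therefore $BU_k$ equals $-\gamma\sum_bp_b(L^{2k-1})_{bb}$ plus a bounded number of products of the entries in \eqref{jen}, each of total degree at most $2k-1$. On the other hand, \eqref{loc} gives $A_0U_k=-\gamma j_1^{(2k-1)}-\gamma j_{N-1}^{(2k-1)}$. The leading terms now combine, because
\[
p_1(L^{2k-1})_{11}+j_1^{(2k-1)}=(L^{2k})_{11},\qquad p_N(L^{2k-1})_{NN}+j_{N-1}^{(2k-1)}=(L^{2k})_{NN}.
\]
Thus $\G U_k\le-\gamma\Lambda_k^{2k}+C(1+\Lambda_k)^{2k-1}$, and the claim follows.

(b) By \eqref{cubic}, the only nonzero derivatives $\partial_1(L^3)_{nn}$ are $3p_1^2+2x_1$ for $n=1$ and $x_1$ for $n=2$. The same holds at the other end. By \eqref{jen}, $|p_b|\le\Lambda$ and $x_1,x_{N-1}\le\Lambda^2$. This gives the first inequality. The second follows since $A_0Y_n=-j_n$.

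(c) Apply Proposition \ref{gen}(c) to $U_k$ and to $U_2+Y_n$. The latter is bounded below, as $|Y_n|\le N(\tr L^4)^{3/4}$.
\end{proof}

These estimates do not prevent the chain from breaking into distant pieces. To exclude this, we weight the conserved densities by the positions of the particles.

\begin{proposition}\label{exist}
The equations \eqref{toda} have exactly one stationary state.
\end{proposition}

\begin{proof}
On an orbit of $A$ with $p_1\equiv0$ we find successively $x_1\equiv P$, $p_2\equiv0$, $x_2\equiv P$, and so on. So uniqueness follows from \eqref{GH} and Proposition \ref{gen}(b).

For existence we construct a function as in Proposition \ref{gen}(a). In this proof the positive constants $c,C$ may depend on $N$. Put
\[
y_n=\sum_{i<n}r_i,\qquad M_k=\sum_ny_n(L^k)_{nn}\quad(k=1,3),\qquad Z=\frac{K^2}H .
\]
We have $A_0y_n=p_n-p_1$ and $\tr L^{k+1}=\sum p_n(L^k)_{nn}+2\sum j_n^{(k)}$. Summation by parts in \eqref{loc} therefore gives
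\begin{equation}\label{vir}
A_0M_k=\tr L^{k+1}-p_1\tr L^k+\sum_n(r_n-2)j_n^{(k)} .
\end{equation}
By \eqref{coer}, $|M_k|\le CHK^{k/2}$ and $|\partial_bM_k|\le CH\Lambda^{k-1}$. By \eqref{GH}, $|\G(1/H)|\le C(1+\Lambda^2)/H^2$. Since $\Lambda^2\le2K$, the product rule \eqref{leib} shows that
\begin{equation}\label{comm}
\Bigl|\G\Bigl(\frac{M_k}H\Bigr)-\frac{\G M_k}H\Bigr|\le C(1+\Lambda^2)\frac{K^{k/2}}H .
\end{equation}

Consider first $k=3$. From \eqref{vir}, Proposition \ref{mom}(b) and $j_n\ge0$, we obtain
\[
\G M_3\ge cK^2-C\Lambda K^{3/2}-CH\Bigl((1+\Lambda)^3+\sum j_n\Bigr).
\]
As $K\le2H$, we have $K^{3/2}/H\le CZ^{1/2}$. Hence, by \eqref{comm},
\[
\G(M_3/H)\ge cZ-C\Bigl(1+\Lambda^4+\sum j_n\Bigr).
\]
Let $V=c_1U_2+c_2\sum Y_n-c_3M_3/H$, where first $c_3$, then $c_2$ and then $c_1$ is chosen large. By Proposition \ref{mom}, there is a constant $C_0>0$ such that
\begin{equation}\label{V}
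\G V\le C_0-(1+\Lambda^4+Z),\qquad V\ge cK^2-C .
\end{equation}

Now consider $k=1$. Since $r_nx_n\le1$, \eqref{vir} gives $A_0M_1\le C(1+K)$. Since $y_1=0$ and $y_N=R$, we have $BM_1=-(P+\gamma p_N)R$. Substituting $PR=H-K-h_0$, we find
\[
\G M_1\le-\Bigl(1+\frac{\gamma p_N}P\Bigr)H+C(1+\Lambda)(1+K).
\]
The term containing $p_N$ can be removed by means of the identities
\begin{equation}\label{lin}
\G R=p_N-p_1,\qquad\G\tr L=-\gamma(p_1+p_N).
\end{equation}
Indeed, for $V'=M_1/H+(\gamma R-\tr L)/(2P)$ we conclude from \eqref{comm} and \eqref{lin} that
\[
\G V'\le-1+C\,\frac{(1+\Lambda)(1+K)}H\le-1+CH^{-1/2}(1+\Lambda^4+Z).
\]
Also $V'\ge-C(1+K)$, because $r_n\ge-x_n$. In view of \eqref{V}, the function $U=2V'+V/C_0$ is bounded below and satisfies
\[
\G U\le-1+\bigl(2CH^{-1/2}-C_0^{-1}\bigr)(1+\Lambda^4+Z).
\]
The right hand side is at most $-1$ when $H$ is large.
\end{proof}

\begin{definition}
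The \emph{heat current} is the mean power supplied by the left bath in the stationary state,
\[
J_N=\av{S_1H}=\gamma\bigl(T_1-\av{p_1^2}\bigr).
\]
For $T_1\ne T_N$, the \emph{conductance} is $\kappa_N=J_N/(T_1-T_N)$. We also put
\[
\kappa_*=\frac{\gamma P}{2(P+\gamma^2)} .
\]
\end{definition}

The number $\kappa_*$ is the conductance of the harmonic chain with free ends and spring constant $P$ \cite{Na}, and $P$ is the curvature of $e^{-r}+Pr$ at its minimum. We can now state the principal theorem.

\begin{theorem}\label{main}
Let $N\ge2$ and $T_1\ne T_N$.

\noindent(a) The current satisfies
\begin{equation}\label{exact}
J_N=\kappa_*\Bigl(T_1-T_N-\frac\gamma P\av{p_1^3+p_N^3}\Bigr).
\end{equation}

\noindent(b) There is a constant $c>0$, depending only on $\gamma$, $P$ and a compact subset of $(0,\infty)$ which contains $T_1$ and $T_N$, such that
\[
c\le\kappa_N\le\frac\gamma2\qquad\text{for all }N .
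\]

\noindent(c) For every $T>0$,
\[
\limsup_{T_1,T_N\to T}\ \sup_{N\ge2}\ \Bigl|\log\frac{\kappa_N}{\kappa_*}\Bigr|\le\Bigl(\frac{2\gamma^2T}{P(P+\gamma^2)}\Bigr)^{1/2}.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{mom}(c), all polynomials in $p_1,p_N,x_1,x_{N-1}$ are integrable, with bounds independent of $N$. So are $x_n$ and $x_np_n$, by \eqref{cubic}. This justifies all the applications of Proposition \ref{gen}(d),(e) which follow.

(a) From \eqref{lin} and \eqref{GH} we get $\av{p_1}=\av{p_N}=0$ and
\begin{equation}\label{temp}
\av{p_1^2}=T_1-J_N/\gamma,\qquad\av{p_N^2}=T_N+J_N/\gamma .
\end{equation}
For $1\le n<N$ we have
\[
\G\sum_{i\le n}p_i=P-\gamma p_1-x_n,\qquad\G\Bigl(\sum_{i\le n}\frac{p_i^2}2+\sum_{i<n}x_i\Bigr)=Pp_1+\gamma(T_1-p_1^2)-x_np_n ,
\]
while $\G(p_N^2/2)=p_N(x_{N-1}-P)+\gamma(T_N-p_N^2)$. Taking means, we obtain
\begin{equation}\label{cur}
\av{x_n}=P,\qquad\av{x_np_n}=\av{x_{N-1}p_N}=J_N .
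\end{equation}
Finally, $A_0\tr L^3=0$, and so
\[
\tfrac13\G\tr L^3=(P-\gamma p_1)(p_1^2+x_1)-(P+\gamma p_N)(p_N^2+x_{N-1})+2\gamma\sum_bT_bp_b .
\]
By \eqref{temp} and \eqref{cur}, the vanishing of the mean of this expression says that
\[
P(T_1-T_N-2J_N/\gamma)-2\gamma J_N-\gamma\av{p_1^3+p_N^3}=0 .
\]
This is \eqref{exact}.

(b) By reflection symmetry we may assume that $\tau=T_1-T_N>0$. By \eqref{ep} and \eqref{temp},
\begin{equation}\label{sig}
D_1+D_N=\sigma=J_N\Bigl(\frac1{T_N}-\frac1{T_1}\Bigr)=\frac{\kappa_N\tau^2}{T_1T_N}.
\end{equation}
In particular $\kappa_N\ge0$. Let $v_b$ be the variance of $p_b^2$. We apply \eqref{tur} to $F=\frac13p_b^3-\av{p_b^2}p_b$, for which $\av{S_bF}=-\gamma\av{p_b^3}$ and $\av{\Gamma_b(F)}=\gamma T_bv_b$. This gives $\gamma\av{p_b^3}^2\le D_bT_bv_b$, and hence
\[
\gamma\av{p_1^3+p_N^3}^2\le\sigma\,(T_1v_1+T_Nv_N).
\]
We insert this bound and \eqref{sig} into \eqref{exact}. With $\theta=\kappa_N/\kappa_*$, the result is
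\begin{equation}\label{key}
(1-\theta)^2\le\delta^2\theta,\qquad\delta^2=\frac{\gamma^2}{2P(P+\gamma^2)}\Bigl(\frac{v_1}{T_N}+\frac{v_N}{T_1}\Bigr).
\end{equation}
Thus $\theta>0$ and $\theta+\theta^{-1}\le2+\delta^2$, so that $\kappa_N\ge\kappa_*/(2+\delta^2)$. Since $v_b\le\av{\Lambda^4}\le C$, the lower bound follows.

For the upper bound, apply \eqref{tur} to $F=p_b^2/2$ to get $J_N^2\le\gamma T_b\av{p_b^2}D_b$. Put $s=J_N/\gamma$, so that $0<s<T_1$. By \eqref{temp} and \eqref{sig},
\[
\frac{sT_N}{T_1-s}+\frac{sT_1}{T_N+s}\le\tau .
\]
The left hand side is strictly increasing in $s$ and equals $\tau$ at $s=\tau/2$. Hence $s\le\tau/2$.

(c) By (b) and \eqref{sig}, $\sigma=O(\tau^2)$ and $\av{p_b^2}=T_b+O(\tau)$, uniformly in $N$. Applying \eqref{tur} to $F=p_b^4/4$ and using the uniform bound for $\av{p_b^6}$, we find $\av{p_b^4}=3T_b\av{p_b^2}+O(\tau)$. Therefore $v_b\to2T^2$, and $\delta^2\to2\gamma^2T/(P(P+\gamma^2))$, uniformly in $N$. It remains to note that $|\log\theta|\le|\theta^{1/2}-\theta^{-1/2}|\le\delta$ by \eqref{key}.
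\end{proof}

In the Gibbs state $e^{-H/T}$, the $p_n$ are independent Gaussian variables of variance $T$, and the $x_n$ are independent Gamma variables of mean $P$ and variance $PT$. So for $2\le n\le N-2$ the local observable
\[
\Theta_n=\frac{j_n}{3P}-P
\]
has mean $T$, and may serve as a thermometer.

\begin{corollary}
(a) In the stationary state, $\av{\Theta_n}$ has the same value for all $2\le n\le N-2$.

\noindent(b) For $1\le n<N$, the total variation distance from the stationary law of $(x_n,p_n)$ to any law which is even in $p_n$ is at least $c|T_1-T_N|^4$. Here $c>0$ depends on the same quantities as in Theorem \ref{main}(b). In particular, as $N\to\infty$, the stationary state does not approach a mixture of Gibbs states at rest at any site.
\end{corollary}

\begin{proof}
(a) For these $n$ we have $\G Y_n=3(P-\gamma p_1)(p_1^2+x_1)+6\gamma T_1p_1-j_n$. Take the mean.

(b) Let $\nu$ be the law in question and $\bar\nu$ its image under $p_n\mapsto-p_n$. By \eqref{cubic}, $|x_np_n|^{4/3}\le x_n^2+x_np_n^2\le\frac43j_n$. Hence \eqref{cur}, H\"older's inequality and Proposition \ref{mom}(c) give
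\[
2|J_N|=\Bigl|\int x_np_n\,d(\nu-\bar\nu)\Bigr|\le C\|\nu-\bar\nu\|^{1/4}.
\]
An even law is at distance at least $\frac12\|\nu-\bar\nu\|$ from $\nu$. Now apply Theorem \ref{main}(b).
\end{proof}

\section{CMV matrices and reservoirs}

Let $\D$ be the open unit disk. For $\alpha=(\alpha_1,\dots,\alpha_N)\in\D^N$, $N\ge2$, put $\alpha_n=0$ for all other $n$, and $\rho_n^2=1-|\alpha_n|^2$. The defocusing AL lattice is the vector field
\begin{equation}\label{al}
A\alpha_n=i\rho_n^2(\alpha_{n-1}+\alpha_{n+1}),\qquad1\le n\le N .
\end{equation}
It preserves the Liouville measure $m=\prod\rho_n^{-2}d^2\alpha_n$. We shall use the abbreviations
\[
s_n=|\alpha_n|^2,\qquad w_n=\bar\alpha_n\alpha_{n+1},\qquad v_n=\rho_n^2\bar\alpha_{n-1}\alpha_{n+1},
\]
and the functions
\[
Q=-\sum\log\rho_n^2,\qquad I_1=\sum w_n,\qquad I_2=\sum\bigl(v_n-\tfrac12w_n^2\bigr),\qquad E=-2\re I_1 .
\]
Here $Q$ is the mass and $E$ the energy. If $\mathcal C$ is the doubly infinite CMV matrix with Verblunsky coefficients $\alpha_n$, then $\bar I_k=-\frac1k\sum_n(\mathcal C^k)_{nn}$ for $k=1,2$ (see \cite{Sp}). Thus $\im I_1$ and $\im I_2$ belong to the AL hierarchy. They will take over the role of $\tr L^3$.

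\begin{proposition}\label{ids}
(a) For $1\le n\le N$ and $1\le n<N$ respectively,
\[
A(-\log\rho_n^2)=2\im(w_{n-1}-w_n),\qquad Aw_n=i(v_{n+1}-v_n+s_n-s_{n+1}).
\]
(b) We have $AQ=AE=0$, and
\[
A\im I_1=s_1-s_N,\qquad A\im I_2=\rho_1^2\re w_1-\rho_N^2\re w_{N-1}.
\]
\end{proposition}

\begin{proof}
(a) This is immediate from \eqref{al}.

(b) As $w_0=w_N=v_1=v_N=0$, summing the identities in (a) gives $AQ=0$ and $AI_1=i(s_1-s_N)$. For $2\le n<N$, use $v_n\bar w_{n-1}=\rho_n^2s_{n-1}w_n$ and $v_n\bar w_n=\rho_n^2s_{n+1}w_{n-1}$ to obtain
\[
Av_n=i\bigl((v_n+\rho_n^2)(w_{n-1}-w_n)+t_n-t_{n-1}\bigr),\qquad t_n=\rho_n^2\rho_{n+1}^2\bar\alpha_{n-1}\alpha_{n+2}.
\]
Since $t_1=t_{N-1}=0$, summation by parts gives
\[
A\sum v_n=\sum_{n<N}w_n\,Aw_n+i(\rho_1^2w_1-\rho_N^2w_{N-1}).
\]
Hence $AI_2=i(\rho_1^2w_1-\rho_N^2w_{N-1})$.
\end{proof}

The Gibbs measures of the lattice are $e^{-\beta E-PQ}m$, with $\beta\in\R$ and $P>0$. At the site $b\in\{1,N\}$ we attach the reservoir with $\Phi_b=\beta_bE+P_bQ$ and with the two vector fields $\sqrt{\gamma/2}\,\rho_b^2\,\partial/\partial\re\alpha_b$ and $\sqrt{\gamma/2}\,\rho_b^2\,\partial/\partial\im\alpha_b$. This is Langevin dynamics for the Poincar\'e metric of the disk; compare \cite{ILLP} for the discrete nonlinear Schr\"odinger equation. Writing $\partial=\partial/\partial\alpha_1$, we have $\Gamma_1(F)=2\gamma\rho_1^4|\partial F|^2$ for real $F$, and
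\begin{equation}\label{S1}
\gamma^{-1}S_1=2\rho_1^4\partial\bar\partial-(P_1+1)\rho_1^2(\alpha_1\partial+\bar\alpha_1\bar\partial)+\beta_1\rho_1^4(\alpha_2\partial+\bar\alpha_2\bar\partial).
\end{equation}
The operator $S_N$ is obtained by the reflection $n\mapsto N+1-n$. In particular,
\begin{equation}\label{SQ}
S_1Q=2\gamma\bigl(1-(P_1+1)s_1+\beta_1\rho_1^2\re w_1\bigr),\qquad\Gamma_1(Q)=2\gamma s_1 .
\end{equation}
So (H1) holds with $h=Q$, and all the functions in the hypothesis of Proposition \ref{gen}(e) are bounded. Condition (H2) follows by induction, because $[\partial_{\alpha_n},A]$ equals $i\rho_{n+1}^2\partial_{\alpha_{n+1}}$ modulo derivatives at the sites up to $n$.

Since $\D^N$ has compact closure, the only obstacle to the existence of a stationary state is that some $|\alpha_k|$ might drift to $1$ and cut the chain in two. We exclude this by the method of average Lyapunov functions from population dynamics \cite{B}.

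\begin{proposition}
For all $\gamma,P_1,P_N>0$ and $\beta_1,\beta_N\in\R$, the diffusion with generator $\G=A+S_1+S_N$ has exactly one stationary state on $\D^N$.
\end{proposition}

\begin{proof}
On an orbit of $A$ with $\alpha_1\equiv0$ we find successively $\alpha_2\equiv0$, $\alpha_3\equiv0$, and so on. So uniqueness follows from Proposition \ref{gen}(b).

The coefficients of the It\^o equation for $\alpha_n$ are polynomials divisible by $\rho_n^2$. Hence the diffusion extends to a Feller process on $\overline\D{}^N$, in which a coordinate that starts in $\D$ stays in $\D$, and a coordinate on the unit circle does not move. Let $\mu$ be a weak limit point of the time averages of the law of the process started at $\alpha=0$. It is invariant. The function $\G Q=S_1Q+S_NQ$ extends continuously to $\overline\D{}^N$, and since $Q\ge0$, its mean under $\mu$ is nonnegative. Its mean under an ergodic measure carried by $\D^N$ is zero, by Proposition \ref{gen}(d). It therefore suffices to show that its mean under every other ergodic measure is negative, for then $\mu$ is carried by $\D^N$. By symmetry, we need only show that $\av{S_1Q}<0$ for such a measure.

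Let $k$ be the first index with $|\alpha_k|=1$. By ergodicity, $k$ and $\alpha_k$ are almost surely constant. If $k=1$, then $S_1Q=-2\gamma P_1<0$ by \eqref{SQ}. If $k>1$, then $(\alpha_1,\dots,\alpha_{k-1})$ is a stationary diffusion on $\D^{k-1}$ of the type considered in Section 2. It has the single reservoir $\Phi=\beta_1E'+P_1Q'$, where $E'=-2\re\sum_{n<k}w_n$ and $Q'=-\sum_{n<k}\log\rho_n^2$. Since $\rho_k=0$, Proposition \ref{ids}(a) gives
\[
AE'=0,\qquad AQ'=-2\im w_{k-1}.
\]
Hence $\av{S_1E'}=\av{\G E'}=0$, and \eqref{ep} becomes $D_1=-P_1\av{S_1Q}$.

Suppose that $D_1=0$. Then $g=fe^{\Phi}$ does not depend on $\alpha_1$, so $S_1^*f=0$. Therefore $Af=0$, that is,
\begin{equation}\label{Ag}
Ag=-2P_1g\im w_{k-1}.
\end{equation}
If $g$ does not depend on $\alpha_1,\dots,\alpha_n$ for some $n\le k-2$, then differentiating \eqref{Ag} with respect to $\alpha_n$ gives $\rho_{n+1}^2\partial_{\alpha_{n+1}}g=0$. By induction $g$ is a positive constant. But then \eqref{Ag} says that $\im(\bar\alpha_{k-1}\alpha_k)$ vanishes identically, which is false. Thus $D_1>0$ and $\av{S_1Q}<0$.
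\end{proof}

The mass current and the energy current in the stationary state are $J^Q_N=\av{S_1Q}=-\av{S_NQ}$ and $J^E_N=\av{S_1E}=-\av{S_NE}$.

\begin{theorem}\label{mainAL}
Let $(\beta_1,P_1)$ and $(\beta_N,P_N)$ lie in a compact subset of $\R\times(0,\infty)$. There are constants $c,C>0$, depending only on this set and on $\gamma$, such that the following hold for all $N\ge2$.

\noindent(a) If $\beta_1=\beta_N$ and $P_1\ne P_N$, then
\[
c\le\frac{J^Q_N}{P_N-P_1}\le C .
\]
(b) If $P_1=P_N$ and $\beta_1\ne\beta_N$, then
\[
c\max(\beta_1^2,\beta_N^2)\le\frac{J_N^E}{\beta_N-\beta_1}\le C .
\]
\end{theorem}

\begin{proof}
By \eqref{ep},
\begin{equation}\label{sigAL}
\sigma=(P_N-P_1)J_N^Q+(\beta_N-\beta_1)J_N^E .
\end{equation}
For each function $F$ used below, $\Gamma(F)$ is bounded independently of $N$. So \eqref{tur} and Proposition \ref{gen}(d) give
\begin{equation}\label{small}
\av{S_bF}=O(\sqrt\sigma),\qquad\av{AF}=O(\sqrt\sigma).
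\end{equation}
Taking $F=Q$ and $F=E$, we see that both currents are $O(\sqrt\sigma)$. Together with \eqref{sigAL}, this proves the two upper bounds.

For the lower bounds, put
\[
u_1=\av{s_1},\qquad z_1=\av{\rho_1^2\re w_1},\qquad\omega_1=\av{\rho_1^4s_2},
\]
and define $u_N,z_N,\omega_N$ by reflection. By Proposition \ref{ids}(b) and \eqref{small}, both $u_1-u_N$ and $z_1-z_N$ are $O(\sqrt\sigma)$. By \eqref{SQ} and \eqref{small},
\begin{equation}\label{bal}
1-(P_b+1)u_b+\beta_bz_b=O(\sqrt\sigma).
\end{equation}
Subtracting these two relations, we obtain, for either value of $b$,
\begin{equation}\label{match}
(P_N-P_1)u_b-(\beta_N-\beta_1)z_b=O(\sqrt\sigma).
\end{equation}
Since the parameters are bounded, the lower bounds follow at once from \eqref{sigAL} if $\sigma$ exceeds a fixed positive constant. We may therefore assume that $\sigma$ is small.

(a) Since $|z_1|\le\sqrt{u_1}$, \eqref{bal} implies $u_1\ge c$. By \eqref{match}, $\sigma\ge c(P_N-P_1)^2$. In view of \eqref{sigAL}, this is the assertion.

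(b) We first show that $\omega_1\ge c$. From \eqref{S1} and Proposition \ref{ids}(a) we compute
\begin{align*}
\gamma^{-1}S_1v_2&=-(P_1+1)\rho_1^2v_2+\beta_1\rho_1^4\rho_2^2w_2,\\
A\im(\rho_1^2w_1)&=\rho_1^2\bigl(2(\im w_1)^2+\re v_2+s_1-s_2\bigr),\\
\gamma^{-1}S_1s_1&=2\bigl(\rho_1^4-(P_1+1)\rho_1^2s_1+\beta_1\rho_1^4\re w_1\bigr).
\end{align*}
Let $\epsilon=\sqrt\sigma+\sqrt{\omega_1}$. Every term bounded by $\rho_1^2|\alpha_2|$ has mean $O(\epsilon)$. Hence, by \eqref{small}, the three identities give successively
\[
\av{\rho_1^2\re v_2}=O(\epsilon),\qquad\av{\rho_1^2s_1}=O(\epsilon),\qquad\av{\rho_1^4}=O(\epsilon).
\]
Adding the last two estimates, we get $1-u_1=O(\epsilon)$. Also $z_1=O(\epsilon)$, so \eqref{bal} yields $P_1=O(\epsilon)$. Thus $\epsilon\ge c$, and since $\sigma$ is small, $\omega_1\ge c$. In the same way, $\omega_N\ge c$.

Next, $\gamma^{-1}S_1w_1=-(P_1+1)\rho_1^2w_1+\beta_1\rho_1^4s_2$. This identity and its reflection give $(P_b+1)z_b=\beta_b\omega_b+O(\sqrt\sigma)$, and consequently $|\beta_b|\le C|z_b|+C\sqrt\sigma$. We multiply by $|\beta_N-\beta_1|$ and use \eqref{match} to conclude that
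\[
|\beta_b|\,|\beta_N-\beta_1|\le C\sqrt\sigma\qquad(b=1,N).
\]
By \eqref{sigAL}, this is the required lower bound.
\end{proof}

\begin{remark}
(a) Theorems \ref{main} and \ref{mainAL} determine the order of the currents, but we have not proved that the currents converge as $N\to\infty$. For the Toda lattice, \eqref{exact} reduces this question to the convergence of $\av{p_1^3+p_N^3}$.

\noindent(b) We have treated the Toda lattice at constant pressure, and not between fixed walls. For the AL lattice with reservoirs which differ in both parameters, \eqref{match} remains valid, but it bounds the entropy production from below only when its two terms do not cancel. We leave these two cases open.
\end{remark}

\end{document}
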